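\documentclass[11pt]{amsart}
\usepackage{amsthm,amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\BB}{\mathfrak{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\title{Isentropes of real polynomials: Kozlovski's conjecture in even degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

The topological entropy $h(f)$ divides a family of interval maps into level sets, called \emph{isentropes}. If $f$ is hyperbolic, then its growth rate $e^{h(f)}$ is an algebraic integer. In this paper we use the arithmetic of this number to study whether hyperbolic maps can be dense in an isentrope.

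Let $\Pol_d$ be the space of real polynomials $f$ of degree $d$ which map $[0,1]$ into itself, satisfy $f(0)=0$ and $f(1)\in\{0,1\}$, and have $d-1$ distinct critical points in $(0,1)$. We write
$$I_d(h):=\{f\in\Pol_d \ :\ h(f)=h\}.$$
These sets are connected \cite{MTr}, \cite{BvS}. A map is \emph{hyperbolic} if all its critical points converge to attracting cycles, and such maps are dense in $\Pol_d$ \cite{KSS}. For $d=2$ they are also dense in $I_2(h)$ for a dense set of values of $h$. Thurston asked about higher degrees (see \cite{Ko}, Question 1):

\medskip
\textbf{Question.} Let $d\geq 3$. Is there a dense set of $h\in[0,\log d]$ for which hyperbolic maps are dense in $I_d(h)$?
\medskip

Kozlovski \cite{Ko} conjectured that this happens for no $h\in(0,\log d)$ at all. He also found an obstruction: under a non-degeneracy condition, a map with exactly one critical point outside the attracting basins cannot be approximated by hyperbolic maps of the same entropy. He argued that every isentrope should contain such a map, but left this open. The difficulty is that, once the entropy is fixed, no parameter is left to steer the last critical orbit. Nor is it enough to look for infinite orbits: if $e^h$ is a Pisot number, every piecewise linear model defined over $\Q(e^h)$ is postcritically finite \cite{Th}.

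We shall prove the conjecture in all even degrees.

\begin{theorem}\label{even}
Let $d\geq 4$ be even and $0<h<\log d$. Then hyperbolic maps are not dense in $I_d(h)$.
\end{theorem}

In odd degree some values of $h$ escape our method. Call an algebraic integer \emph{nilpotent modulo $2$} if its minimal polynomial is congruent modulo $2$ to a power of $x$, or equivalently if every prime above $2$ divides it. For $n\geq1$, let $\lambda_n\in[2,3)$ be the positive root of
$$x^n=2(x^{n-1}+\dots+x+1).$$
This is an increasing sequence, with $\lambda_1=2$ and $\lambda_2=1+\sqrt3$.

\begin{theorem}\label{odd}
Let $d$ be odd and $0<h<\log d$, and suppose that hyperbolic maps are dense in $I_d(h)$.
\begin{enumerate}
\item If $d\geq5$, then $e^h$ is an algebraic integer in $(d-1,d)$ which is nilpotent modulo $2$.
\item If $d=3$, then $e^h=\lambda_n$ for some $n$.
\end{enumerate}
\end{theorem}

In particular, the answer to Thurston's question is negative for every $d\geq3$. We do not decide the values left in Theorem \ref{odd}. Both theorems remain true if one adds to $\Pol_d$ the maps with $f(0)=1$ or with degenerate critical points, since $\Pol_d$ is open in the larger space.

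The proof builds on two ideas from Tiozzo's study of Galois conjugates of entropies of unimodal maps \cite{Ti}. The first is that the conjugates inside the unit disk are governed by the \emph{end} of a periodic itinerary, which can be chosen independently of its beginning. The second, used there through a lemma of Poonen, is that reduction modulo $2$ erases the signs in a kneading polynomial. In \cite{Ti} the slope varies, and these ideas produce conjugates at prescribed locations. Here the slope is fixed, and we apply them to the position of a turning point: the first prevents its orbit from closing up, and the second prevents it from merging with the other turning orbits.

The argument is organized as follows. In section \ref{s:review} we reduce the problem to the construction of certain piecewise linear maps, which we call witnesses. This step is a version of Kozlovski's obstruction. Slopes $\lambda>2$ which are not nilpotent modulo $2$ are treated in section \ref{s:disk}. For nilpotent slopes, turning orbits can merge on whole intervals of parameters, a phenomenon known as \emph{matching} (see e.g.\ \cite{BCK}). In sections \ref{s:nil} and \ref{s:three} we construct cycles which can only be entered within a bounded time, and use them to rule out matching. Section \ref{s:small} deals with $\lambda<2$ and completes the proof.

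\section{Review of constant slope maps}\label{s:review}

Let $\lambda>1$. A \emph{$\lambda$-expander with $k$ laps} is a continuous self-map $g$ of an interval $[e_-,e_+]$, with $g(e_-)=e_-$ and $g(e_+)\in\{e_-,e_+\}$, which has turning points $c_1<\dots<c_{k-1}$ and slope $(-1)^{j-1}\lambda$ on its $j$-th lap. Its entropy is $\log\lambda$. When we define $g$ on a smaller invariant interval, it is understood that the first and last branches are prolonged until the boundary conditions hold. We shall write
$$\Sigma_j:=1+\lambda+\dots+\lambda^{j-1}.$$

\begin{theorem}[\cite{MT}]\label{MT}
Let $f\in\Pol_d$ have entropy $\log\lambda>0$. Then there are a continuous non-decreasing map $\pi$ from $[0,1]$ onto a non-degenerate interval, and a continuous self-map $g$ of that interval, such that $\pi\circ f=g\circ\pi$. On the image of the $j$-th lap of $f$, which may be a point, $g$ is affine with slope $(-1)^{j-1}\lambda$.
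\end{theorem}

\begin{lemma}\label{hyp}
The map $\pi$ is constant on each component of the basin of an attracting cycle. If $f$ is hyperbolic, then for each critical point $\gamma$ the $g$-orbit of $\pi(\gamma)$ contains a periodic point $\pi(\gamma')$ with $\gamma'$ critical, and $\lambda$ is an algebraic integer.
\end{lemma}

\begin{proof}
Since $g$ expands on both sides of a periodic point, an orbit which converges to a cycle lands on it. So $\pi$ maps a basin to a countable set, which gives the first claim. The second follows because $f$ has negative Schwarzian derivative, so every immediate basin contains a critical point \cite{MS}. Thus $g$ has a Markov partition, and $\lambda$ is an eigenvalue of its transition matrix.
\end{proof}

Let $g$ be an expander. A point is \emph{captured} if its orbit contains a periodic turning point. Any vector $(x_1,\dots,x_{k-1},w)\in\R^k$ determines affine maps $G_1,\dots,G_k$ of slopes $\lambda,-\lambda,\dots$ by the conditions $G_1(x_1)=w$ and $G_j(x_j)=G_{j+1}(x_j)$. The vector $(c_1,\dots,c_{k-1},g(c_1))$ gives the branches of $g$. If $c_i$ is captured, then its orbit visits some laps $j_1,\dots,j_r$ and first meets a turning point again at some $c_j$. We associate to $c_i$ the linear equation
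\begin{equation}\label{relation}
G_{j_r}\circ\dots\circ G_{j_1}\circ G_i(x_i)=x_j.
\end{equation}
The images of the vector of $g$ under the maps $x\mapsto\alpha x+\beta$ form a plane of solutions of these equations. We call $g$ \emph{rigid} if there are no other solutions. To check this, it is enough to fix the affine coordinate, for instance by prescribing $x_1$ and $w$, and to see that the solution is then unique.

\begin{definition}
An expander is a \emph{witness} if it is rigid, exactly one of its turning points is not captured, all its turning values lie in $(e_-,e_+)$, and the image of its first lap contains a captured point.
\end{definition}

\begin{proposition}\label{obstruction}
Let $d\geq3$. If there is a witness of slope $\lambda$ with at most $d$ laps, then hyperbolic maps are not dense in $I_d(\log\lambda)$.
\end{proposition}

We need two lemmas, whose proofs are given in the appendix.

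\begin{lemma}\label{addlap}
If there is a witness of slope $\lambda$ with $k$ laps, then there is one with $k+1$ laps.
\end{lemma}

\begin{lemma}\label{realize}
Let $g$ be a $\lambda$-expander with $d$ laps. Then some $f\in I_d(\log\lambda)$ is semiconjugate to $g$ by a non-decreasing map sending its critical points $\gamma_j$ to the $c_j$. Moreover, if $c_i$ is captured and $g^r(c_i)=c_j$, then $f^r(\gamma_i)=\gamma_j$.
\end{lemma}

\begin{proof}[Proof of Proposition \ref{obstruction}]
By Lemma \ref{addlap} there is a witness $g$ with exactly $d$ laps. Let $f$ be given by Lemma \ref{realize}. Let $\tilde f\in I_d(\log\lambda)$ be close to $f$, with critical points $\tilde\gamma_j$, and let $\tilde\pi$, $\tilde g$ be given by Theorem \ref{MT}.

Consider a captured $c_i$ and its equation \eqref{relation}. Then $f^{r+1}(\gamma_i)=\gamma_j$, and this point is in the basin of a superattracting cycle. Hence the orbit of $\tilde\gamma_i$ visits the same laps $j_1,\dots,j_r$, and $\tilde f^{r+1}(\tilde\gamma_i)$ lies in the same basin component as $\tilde\gamma_j$. By Lemma \ref{hyp}, the vector with $x_j=\tilde\pi(\tilde\gamma_j)$ and $w=\tilde g(x_1)$ solves \eqref{relation}.

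By rigidity, this vector is the image of that of $g$ under a map $x\mapsto\alpha x+\beta$, with $\alpha\geq0$ since $\tilde\pi$ is monotone. If $\alpha=0$, then $|\tilde g(x)-\beta|=\lambda|x-\beta|$, which is impossible for a self-map of a non-degenerate compact interval. So $\tilde g$ is an affine copy of $g$, and one of its turning points is not captured. By Lemma \ref{hyp}, $\tilde f$ is not hyperbolic.
\end{proof}

By Lemma \ref{realize} the isentropes are non-empty. If $\lambda$ is not an algebraic integer, then $I_d(\log\lambda)$ contains no hyperbolic map. So from now on $\lambda$ is an algebraic integer.

\section{Inside the disk: prescribing the end of an itinerary}\label{s:disk}

In this section we prove the following.

\begin{proposition}\label{nonnil}
If $\lambda>2$ is not nilpotent modulo $2$, then there is a witness of slope $\lambda$ with $k=\lfloor\lambda\rfloor+1$ laps.
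\end{proposition}

Take $N$ so large that $u:=1/\Sigma_N<k-\lambda$, and set $b:=u+\lambda$. For $\frac12(b+k-2)<a<k-1$, we define a self-map of $[u,b]$ by
\begin{equation}\label{zigzag}
g_a(x):=u+\lambda\dist(\min\{x,2a-x\},\,2\Z).
\end{equation}
Its turning points are $1,2,\dots,k-2$ and $a$. The odd integer turning points map to $b$. The even ones map to $u$, whose orbit $u\Sigma_1,u\Sigma_2,\dots$ reaches $1$ through the first lap. Each branch has the form
\begin{equation}\label{branch}
x\mapsto\pm\lambda(x-2\chi a)+u+2\lambda m,\qquad m\in\Z,\ |m|\leq k,
\end{equation}
where $\chi=1$ on the last lap and $\chi=0$ otherwise.

The function $X_j(a):=g_a^j(b)$ is piecewise affine. Its slopes $B_j$ satisfy $|B_1|=2\lambda$ and $|B_{j+1}|\geq\lambda(|B_j|-2)$. Since $2\lambda>2\lambda/(\lambda-1)$, we have $|B_j|\geq2\lambda$, and $|B_j|\geq c\lambda^j$ for some $c>0$.

Suppose that the first turning point on the orbit of $b$ is $1$. Then $1,\dots,k-2$ are captured, and $g_a$ is rigid. Indeed, fix $x_1=1$ and $w=b$. The equations \eqref{relation} force the turning values at $x_2,\dots,x_{k-2}$ to be $u,b,u,\dots$, so $x_j=j$ for $j\leq k-2$, and then they determine $a$ because $B_j\neq0$. Thus $g_a$ is a witness unless $a$ is captured.

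We call a place $\nu$ of $\Q(\lambda)$ \emph{small} if $|\lambda|_\nu<1$. There are finitely many of them. The next lemma is where we prescribe the end of the itinerary.

\begin{lemma}\label{suffix}
Let $\delta>0$. For each large $P$ there is a parameter $a=a(P)\in\Q(\lambda)$, within $\delta$ of $k-1$, such that $1$ has period $P$ and its orbit meets no other turning point. These can be chosen so that $|a(P)|_\nu\to\infty$ as $P\to\infty$, at every small place $\nu$.
\end{lemma}

\begin{proof}
We may assume that $\delta$ is small. Start with the interval $U_1=(k-1-\delta,k-1)$. Suppose that $X_j$ is affine on $U_j$. It meets each turning point, including $a$, at most once. If it meets at most one of them, let $U_{j+1}$ be the longer of the resulting open pieces. This cannot continue forever, since $X_j(U_j)$ has length at least $c\delta(\lambda/2)^j$. So some $X_j$ crosses an entire lap between two turning points. On the corresponding open parameter interval $U$, the function $X_{j+1}(a)=Ba+C$ is affine, with $B,C\in\Q(\lambda)$, and its image contains $(u+\lambda\delta,b-\lambda\delta)$.

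Let $\zeta_L$ be the $L$-th preimage of $1$ under the second branch $x\mapsto u+\lambda(2-x)$. If $p\neq1$ is the fixed point of this branch, then
$$\zeta_L=p+(-\lambda)^{-L}(1-p).$$
For $L\geq1$ these points lie in $(1,\zeta_1]$, which for small $\delta$ is contained both in $X_{j+1}(U)$ and in the interior of the second lap. For $a=(\zeta_L-C)/B$, the point $1$ has period $L+j+2$. Finally, $|\zeta_L|_\nu\to\infty$ at every small place.
\end{proof}

The following lemma will show that $a$ is not periodic. Its finiteness argument is the classical one for expansions in a Pisot base (see \cite{Sch}, \cite{Th}).

\begin{lemma}\label{unbounded}
Let $\lambda>2$ be an algebraic unit. Let $A_0=1$, and for each $t\geq1$ suppose that
$$A_{t-1}=\pm\lambda A_t\qquad\text{or}\qquad A_{t-1}=\pm\lambda(A_t-2).$$
If $\lambda<3$, assume also that the sign in the second formula is always $+$, and that $A_t<\lambda$ for all $t$. Then the sequence $A_t$ is unbounded at some small place.
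\end{lemma}

\begin{proof}
By induction we have $|A_t|<3$ if $\lambda>3$, and $-1<A_t<\lambda$ if $\lambda<3$. In both cases the first formula gives $|A_t|<1$ and the second gives $A_t>1$. Hence for $t\geq1$ we have
$$|A_t|\neq1,\qquad |A_{t-1}|=\lambda\dist(|A_t|,\{0,2\}).$$
If $A_t=A_{t'}$ with $t<t'$, it would follow that $|A_{t'-t}|=|A_0|=1$. So the $A_t$ are distinct algebraic integers.

At the places where $|\lambda|_\nu>1$ the sequence is bounded, because $A_t$ is obtained from $A_{t-1}$ by one of finitely many contractions. Only finitely many integers of $\Q(\lambda)$ have all their conjugates in a given disk. So we are done if $\lambda$ has no conjugate on the unit circle.

Otherwise the minimal polynomial of $\lambda$ is reciprocal, and there is an embedding $\sigma$ with $\sigma(\lambda)=\mu:=1/\lambda$. If $\lambda>3$, the maps $\pm\mu x$ and $\pm\mu(x-2)$ send $I=[-1,1]$ into its interior. If $\lambda<3$, the maps $\pm\mu x$ and $\mu(x-2)$ do the same for $I=[-2,1]$. In both cases $\dist(\sigma A_{t-1},I)\leq\mu\dist(\sigma A_t,I)$. If $\sigma A_t$ were bounded, we would get $\sigma A_1\in I$, so that $\sigma A_0=1$ would be interior to $I$, which is false.
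\end{proof}

\begin{proof}[Proof of Proposition \ref{nonnil}]
Let $\pp$ be a prime above $2$ which does not divide $\lambda$, with valuation $v$. Choose $M$ with $\Sigma_M\in\pp$, for instance twice the order of $\lambda$ modulo $\pp$. Then $\Sigma_j\equiv1\bmod\pp$ whenever $j\equiv1\bmod M$. For each large $N\equiv1\bmod M$, Lemma \ref{suffix} gives a parameter $a$ within $1/N$ of $k-1$, with period $P\equiv1\bmod M$, such that $|a|_\nu\geq N(1+|u|_\nu)$ at all small places.

We first claim that the orbit of $a$ avoids $1,\dots,k-2$. If $v(a)\geq0$, then all branches \eqref{branch} reduce modulo $\pp$ to $x\mapsto\lambda x+1$. The equation $g_a^P(1)=1$ then gives
$$1\equiv\lambda^P+\Sigma_P=1+\lambda\Sigma_P\equiv1+\lambda,$$
which is false. So $v(a)<0$. By \eqref{branch}, every point on the orbit of $a$ has valuation $v(a)$, and the claim follows.

It remains to exclude that $a$ is periodic for all these $N$. Suppose it is, and let $y_0=a,y_1,y_2,\dots$ run backwards through its cycle. Passing to a subsequence of $N$, we may assume that each $y_t$ lies in a fixed lap and converges in $\R$. Define $A_0=1$ and $A_{t-1}=\pm\lambda(A_t-2\chi)$, where the sign and $\chi$ are those of the lap of $y_t$.

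Fix a small place $\nu$. By \eqref{branch}, the periodic sequence $y_t/a$ satisfies the same recursion as $A_t$, up to errors which tend to $0$ at $\nu$, uniformly in $t$, as $N\to\infty$. If $\nu$ were non-archimedean, this would give $\max_t|y_t/a|_\nu<1$ for large $N$, although $y_0/a=1$. So $\lambda$ is a unit. At an archimedean $\nu$ we get
$$\max_t|y_t/a|_\nu\leq\frac{2|\lambda|_\nu}{1-|\lambda|_\nu}+o(1).$$
Since $y_t/a\to A_t$ at $\nu$ for each $t$, the sequence $A_t$ is bounded at every small place.

If $\lambda>3$, this contradicts Lemma \ref{unbounded}. If $\lambda<3$, then the last lap is increasing, and we only have to check that $A_t<\lambda$. The real limits $\bar y_t\in[0,\lambda]$ form a backward orbit of $\bar y_0=2$ under the branches $\lambda x$, $\lambda(2-x)$, $\lambda(x-2)$. The differences $E_t=\bar y_t-A_t$ satisfy $E_0=1$, and $E_t$ equals either $E_{t-1}/\lambda$ or $2-E_{t-1}/\lambda$. So $0<E_t<2$, and $A_t<\lambda$ as required.
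\end{proof}

\section{Nilpotent slopes: a cycle in the first lap}\label{s:nil}

If $\lambda$ is nilpotent modulo $2$, the congruence used above is no longer available. We shall instead place a whole cycle in the first lap, in such a way that the remaining turning point can only enter it early.

\begin{proposition}\label{nil}
Let $\lambda$ be irrational and nilpotent modulo $2$.
\begin{enumerate}
\item If $\lambda>3$, there is a witness of slope $\lambda$ with $k$ laps, where $k$ is the least even integer larger than $\lambda$.
\item If $1+\sqrt3\leq\lambda<3$, there is a witness of slope $\lambda$ with $4$ laps.
\end{enumerate}
\end{proposition}

Let $n\geq2$ be the degree of $\lambda$, and let $R\subset\R$ be the localization of $\Z[\lambda]$ at the maximal ideal $\mm=(2,\lambda)$. Then $R/2R=\mathbb{F}_2[x]/(x^n)$, so
$$\lambda^n\in2R,\qquad\lambda\notin(2,\lambda^2).$$
Here it is important to work with $\Z[\lambda]$ rather than with the full ring of integers, where $\lambda$ may be divisible by $2$.

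We write an expander with $e_-=0$ as $g(x)=(-1)^j\lambda(q_j-x)$ on the $j$-th lap. Thus $q_1=0$ and $c_j=(q_j+q_{j+1})/2$. We set $a:=c_1$ and $z_j:=g^j(a)$.

\begin{lemma}\label{protect}
Suppose that $c_2$ is periodic with orbit $C=\{\lambda\eps,\lambda^2\eps,\dots,\lambda^N\eps=c_2\}$, whose other points lie in the first lap, and that $c_3,\dots,c_{k-1}$ eventually map into $C$. Suppose moreover that
\begin{enumerate}
\item[(i)] $c_2$ is the only preimage of $\lambda\eps$ in $[a,\max g]$;
\item[(ii)] $\eps,q_2,\dots,q_k$ lie in $R$, and are all congruent to $\lambda$ modulo $(2,\lambda^2)$.
\end{enumerate}
If $a$ is captured, then $z_{n+1}\in C$.
\end{lemma}

\begin{proof}
Let $\BB:=\lambda\mm\subset(2,\lambda^2)$. Since $\lambda q_j\in\BB$ for all $j$, induction gives $z_j\in\pm\lambda^ja+\BB$. As $2a=q_2\in\mm$ and $\lambda^n\in2R$, we get $z_j\in\BB$ for all $j\geq n+1$. On the other hand $a\notin R$, because $q_2\notin2R$. So $a$ is not periodic, and if it is captured then its orbit enters $C$.

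Let $z_j$ be the last point outside $C$, and let $z_{j+1}=\lambda^s\eps$ with $1\leq s\leq N$. We may assume $j\geq1$. If $z_j$ is in the first lap, then $s=1$ and $z_j=\eps$. If it is in a lap $l\geq2$, then $s\geq2$ by (i), and $z_j=q_l\pm\lambda^{s-1}\eps$. In both cases $z_j\equiv\lambda$ modulo $(2,\lambda^2)$. Hence $z_j\notin\BB$, and $j\leq n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{nil}]
In each case we define a family in which the $q_j$ are affine functions of two small positive parameters $\eps,\eps'$. The point $c_2$ will map to $\lambda\eps$, and each of $c_3,\dots,c_{k-1}$ will map to $\lambda\eps'$ in one or two steps. We then fix $i\geq1$, and for large $N$ we impose
\begin{equation}\label{impose}
\eps'=\lambda^i\eps,\qquad c_2=\lambda^N\eps.
\end{equation}
Since $a=(c_2+\eps)/2>c_2/\lambda$, this produces a cycle $C$ as in Lemma \ref{protect}. For a given itinerary of $z_0,\dots,z_n$, we can write
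$$z_{n+1}=z^0+A\eps'+B\eps,$$
where $z^0$ is the value at $\eps=\eps'=0$, and the pair $(A,B)$ takes finitely many values. We shall check in both cases that
\begin{equation}\label{AB}
A\neq0,\qquad|B|>1.
\end{equation}

\emph{Case (1).} Set $w_2=\eps$, $w_j=\eps'$ for even $j\geq4$, and $w_j=\eps'/\lambda$ for odd $j\geq3$. Define $q_k=\lambda$, and for $2\leq j<k$
$$q_j=q_{j+1}+2w_j\quad(j\text{ even}),\qquad q_j=q_{j+1}+2w_j-2\quad(j\text{ odd}).$$
This is an expander on $[0,\lambda]$. The minima $c_4,c_6,\dots$ map to $\lambda\eps'$. The maxima $c_3,c_5,\dots$ map to $\lambda-\eps'$ in the last lap, and then to $\lambda\eps'$. With $\theta=\lambda-k+2\in(0,2)$ and $\alpha=k-4+(k-2)/\lambda$, we have
$$c_2=\theta+\eps+\alpha\eps',$$
and $g(a)$ is close to $\lambda\theta/2<\lambda$. The unique solution of \eqref{impose} is
$$\eps=\frac{\theta}{\lambda^N-1-\alpha\lambda^i}.$$
Since $k$ is even, we have $\theta\equiv\lambda$ and $\alpha\lambda^i\equiv0$ modulo $2R$, and (ii) follows. For (i), note that the other minima are higher than $\lambda\eps$, while the preimage $\lambda-\eps$ in the last lap exceeds $\max g=\lambda-\eps'$. The map is rigid: in the coordinate where $e_-=0$ and $q_k=\lambda$, the equations \eqref{relation} force the above values of the $w_j$ together with \eqref{impose}.

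Let $\partial$ be the derivative with respect to $\eps$ or to $\eps'$, and let $W=\partial a$, which equals $1$ or $\alpha/2$ respectively. Then $0\leq\partial q_j\leq2W$ for all $j$, so
$$\partial z_1=\lambda W,\qquad|\partial z_{j+1}|\geq\lambda(|\partial z_j|-2W).$$
As $\lambda>3$, we get $|\partial z_j|\geq\lambda W$ for all $j\geq1$, which proves \eqref{AB}.

\emph{Case (2).} Take $k=4$, and with $b=1+\eps-\eps'$ set
$$q_2=1+\eps,\qquad q_3=1-\eps,\qquad q_4=q_3+2b/\lambda.$$
Then $c_2=1$, and \eqref{impose} gives $\eps=\lambda^{-N}$. The point $c_3=1-\eps+b/\lambda$ maps to $b$ in the second lap, and then to $\lambda\eps'$. In the coordinate where $e_-=0$ and $c_2=1$, the two equations \eqref{relation} determine first $\eps$ and then $b$, so the map is rigid. Since $1+1/\lambda\leq\lambda/2<1+2/\lambda$, the point $z_1=\max g=\lambda(1+\eps)/2$ satisfies
$$c_3<z_1<q_4-\eps.$$
The second inequality gives (i), and (ii) holds after rescaling by $\lambda^{N+1}$. The first inequality says that $z_1$ is in the last lap. For the derivative in $\eps'$, this gives $\partial z_2=-2$, and afterwards $|\partial z_{j+1}|\geq\lambda|\partial z_j|-2$. For the derivative in $\eps$, it gives $|\partial z_2|=\lambda^2/2+\lambda-2>4$, and afterwards $|\partial z_{j+1}|\geq\lambda(|\partial z_j|-1)$. Both sequences increase in absolute value, which proves \eqref{AB}.

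\emph{Conclusion.} In both cases $c_2=c^0+\alpha\eps'+\beta\eps$ with $c^0>0$ and $\beta\in\{0,1\}$, where $\alpha=0$ in case (2). The map is a witness unless $a$ is captured. So suppose that for every $i$ the point $a$ is captured for all large $N$. By Lemma \ref{protect}, $z_{n+1}=\lambda^s\eps$ with $1\leq s\leq N$. For fixed $i$ we have $\eps\to0$ as $N\to\infty$, and one pair $(A,B)$ occurs for infinitely many $N$. We may assume that this pair is the same for infinitely many $i$.

If $z^0=0$, then $A+B\lambda^{-i}$ is a power of $\lambda$ for all these $i$. It converges to $A\neq0$, so it is eventually constant. Hence $B=0$, contradicting \eqref{AB}.

If $z^0\neq0$, then $z_{n+1}=\lambda^{s-N}c_2$ converges to $z^0$. So $r=N-s\geq0$ is eventually constant, and it is determined by $z^0=\lambda^{-r}c^0$. Comparing coefficients of $\eps$, we get $A\lambda^i+B=\lambda^{-r}(\alpha\lambda^i+\beta)$ for infinitely many $i$. Hence $B=\lambda^{-r}\beta$, again contradicting \eqref{AB}.
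\end{proof}

The rational slopes which are nilpotent modulo $2$ are the even integers. For them we give explicit examples.

\begin{proposition}\label{integer}
There is a witness of slope $2$ with $4$ laps. For each even integer $\lambda\geq4$, there is a witness of slope $\lambda$ with $\lambda+1$ laps.
\end{proposition}

\begin{proof}
For $\lambda=2$, take the map of $[0,350]$ with branches $2x$, $640-2x$, $2x-384$, $700-2x$ and turning points $160$, $256$, $271$. Their orbits are
\begin{gather*}
160,\,320,\,60,\,120,\,240,\,160,\dots;\qquad256,\,128,\,256,\dots;\\
271,\,158,\,316,\,68,\,136,\,272,\,156,\,312,\,76,\,152,\,304,\,92,\,184,\,272,\dots
\end{gather*}
So only $c_3$ is not captured. If we fix $e_-=0$ and $c_1=160$, the equations \eqref{relation} read $c_2=2(640-2c_2)$ and $640-16(q_4-320)=160$, so the map is rigid.

For $\lambda\geq4$, take \eqref{zigzag} with $k=\lambda+1$, $u=1/(\lambda+1)$ and $a=\lambda-1/\lambda$. Then $g(u)=1$, $g(b)=3$ and $g(3)=b$. So the integer turning points are captured, and rigidity follows as in section \ref{s:disk}. The orbit
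$$a\mapsto1+u\mapsto\lambda-1+2u\mapsto\lambda-2+3u\mapsto3-2u\mapsto\lambda-2+3u$$
meets no turning point after $a$.
\end{proof}

\section{Maps with three laps}\label{s:three}

Let us now treat the nilpotent slopes between $2$ and $3$.

\begin{proposition}\label{three}
Let $\lambda\in(2,3)$ be nilpotent modulo $2$, and different from all the $\lambda_n$. Then there is a witness of slope $\lambda$ with $3$ laps.
\end{proposition}

We put the turning points at $0$ and $1$, and for $\lambda-1<u<2$ we set
$$g(y)=u+\lambda\varphi(y),\qquad
\varphi(y)=\begin{cases}y&y\leq0\\-y&0\leq y\leq1\\y-2&y\geq1.\end{cases}$$
The interval $[u-\lambda,u]$ is invariant. Write $y_j=g^j(0)$ and $z_j=g^j(1)$. For a given itinerary, the derivative of $y_j$ or $z_j$ with respect to $u$ has the form $1\pm\lambda\pm\dots\pm\lambda^{j-1}$, which is non-zero since $\lambda>2$. So if $0$ is periodic and $1$ is not captured, then $g$ is a witness.

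Let $v$ be the valuation at a prime above $2$, normalized by $v(\lambda)=1$, and let $\tau:=v(2)$. Suppose that $0$ is periodic. Then $u(1\pm\lambda\pm\cdots)\in2\lambda\Z[\lambda]$, so $v(u)\geq\tau+1$. By induction,
\begin{equation}\label{vals}
v(y_j)\geq\tau+1,\qquad v(z_j)=j\ \text{ if }j<\tau+1,\qquad v(z_j)\geq\tau+1\ \text{ otherwise.}
\end{equation}
In particular $1$ is not periodic.

If $1$ is captured, let $z_j$ be the last point of its orbit outside the cycle of $0$, and let $y$ be the point of the cycle with $\varphi(y)=\varphi(z_j)$. We have $y\neq0$, since $0$ is the only preimage of $u$ in $[u-\lambda,u]$. If one of $y$, $z_j$ is in the third lap, then $z_j=\pm2\pm y$ has valuation $\tau$, so $j=\tau$. Therefore
\begin{equation}\label{entry}
\text{either }j=\tau,\quad\text{or }z_j=-y\text{ with }y\neq0\text{ in one of the first two laps.}
\end{equation}

The next lemma converts a bound on the entry time into information on the itinerary of $1$.

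\begin{lemma}\label{robust}
Let $u_*\in(\lambda-1,2]$, and let $(Y_i)$ be a periodic sequence of real numbers. Consider a sequence of parameters $u=u_*-\kappa$, with $\kappa\downarrow0$, for which $0$ has period $P\to\infty$ and
$$y_i=Y_i-\kappa\Sigma_i\qquad(1\leq i\leq P).$$
Suppose that for some fixed $J\geq2$ the point $z_J$ always lies on the cycle of $0$. Then, for $u$ slightly smaller than $u_*$, none of $z_1,\dots,z_{J-1}$ is in the middle lap, and $z_J(u_*)=Y_J$.
\end{lemma}

\begin{proof}
For $u$ slightly smaller than $u_*$, each of $z_1,\dots,z_{J-1}$ stays in the interior of a fixed lap. So $z_J=z_J(u_*)-\kappa S$ with $S=1\pm\lambda\pm\dots\pm\lambda^{J-1}$, and all the signs are $+$ exactly when the middle lap is avoided. Since $z_1<0$, the two leading terms of $S$ have the same sign. Hence
$$\lambda^{J-1}<|S|\leq\Sigma_J.$$
Write $z_J=y_i$ with $1\leq i\leq P$. Along a subsequence, both $D=Y_i-z_J(u_*)$ and $Y=Y_P=\kappa\Sigma_P>0$ are constant, and we have
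$$(\Sigma_i-S)/\Sigma_P=D/Y.$$
If $D\neq0$, then $\rho=P-i$ is bounded, so we may take it constant. Substituting $\Sigma_i=\lambda^{-\rho}(\Sigma_P-\Sigma_\rho)$ and letting $P\to\infty$, we find $S=-\lambda^{-\rho}\Sigma_\rho$. This has modulus less than $1$, a contradiction. So $D=0$ and $S=\Sigma_i$. Since $\Sigma_{J-1}<\lambda^{J-1}$, it follows that $i=J$ and that all the signs are $+$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{three}]
Suppose by contradiction that $1$ is captured whenever $0$ is periodic. We shall apply Lemma \ref{robust} twice.

\emph{The first family.} For $u=2-2/\Sigma_P$ with $P$ large, we have $y_i=2-(2-u)\Sigma_i$ for $1\leq i\leq P$. So $0$ has period $P$, and the rest of its cycle is in the third lap. By \eqref{entry}, the lemma applies with $u_*=2$, $Y_i=2$ and $J=\lceil\tau\rceil+2$.

Set $\delta_j=2-z_j(2)$. Then $\delta_1=\lambda$ and $\delta_J=0$, and for $j<J$ we have
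$$\delta_{j+1}=\lambda(\delta_j-2\chi_j),$$
where either $\delta_j\geq2$ and $\chi_j=1$, or $\delta_j\leq1$ and $\chi_j=0$. Let $m$ be minimal with $\delta_{m+1}=0$. Then $\chi_1=\chi_m=1$ and
$$\lambda^m=2\sum_{j=1}^m\chi_j\lambda^{m-j},$$
so $\tau=m$. Since $\lambda\neq\lambda_m$, there is an index $t<m$ with $\chi_t=0$ and $\chi_{t+1}=1$. We set $N=t+1$, so that $3\leq N\leq\tau$.

\emph{The second family.} Let $u_*=2-2/\Sigma_N$. If $l\leq t$ is the first index with $\chi_l=0$, then
$$\delta_l=\frac{2\lambda-\lambda^l(3-\lambda)}{\lambda-1}\leq1.$$
Hence $(3-\lambda)\Sigma_N>(3-\lambda)\lambda^l>2$, which means that $u_*>\lambda-1$.

Let $(Y_i)$ be the orbit of $0$ at $u_*$. It has period $N$, and $Y_i=2(\lambda^i+\dots+\lambda^{N-1})/\Sigma_N$ for $1\leq i<N$. For large $r$, set
$$P=rN+N-1,\qquad\kappa=Y_{N-1}/\Sigma_P,\qquad u=u_*-\kappa.$$
We claim that $y_i=Y_i-\kappa\Sigma_i$ for $1\leq i\leq P$. It is enough to check that for $i<P$ these numbers are negative when $N$ divides $i$, which is clear, and larger than $1$ otherwise. Note that $\kappa\Sigma_i<\lambda^{i-P}Y_{N-1}$. If $rN<i<P$, this gives $Y_i-\kappa\Sigma_i>Y_{N-1}$. If $i<rN$ and $N\nmid i$, it gives
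$$Y_i-\kappa\Sigma_i>(1-\lambda^{-N})Y_{N-1}=2(\lambda-1)/\lambda>1.$$
This proves the claim, and $0$ has period $P$.

Next we show that the index $j$ in \eqref{entry} is less than $\tau+N$. If not, then $z_j=-y_{qN}>0$ for some $1\leq q\leq r$. We prove by induction on $s\leq N-1$ that
$$v(z_{j-s}-y_{qN-s})\geq2\tau+1-s,$$
and that $z_{j-s}$ is in the third lap when $s\geq1$. The case $s=0$ follows from \eqref{vals}. Given the case $s-1$, the difference $\varphi(z_{j-s})-(y_{qN-s}-2)$ has valuation at least $2\tau+1-s>\tau$. So $\varphi(z_{j-s})$ has valuation exactly $\tau$. But $v(z_{j-s})>\tau$ by \eqref{vals}, so $z_{j-s}$ is in the third lap, and the induction is complete. Now $z_{j-N+1}\leq u=y_1$ and the third branch is increasing, so $z_j\leq y_N<0$, a contradiction.

Thus Lemma \ref{robust} applies with $J=\tau+N$, and for large $r$ the points $z_1,\dots,z_t$ avoid the middle lap. We deduce by induction that $z_j=y_j-\delta_j$ for $j\leq t$. Indeed $1<y_j<2$, so if $\chi_j=1$ then $z_j<0$, while if $\chi_j=0$ then $z_j>0$ and $z_j$ must be in the third lap. In particular $z_t\geq1$. On the other hand, $y_t<Y_{N-1}=2-u_*/\lambda$ and $\delta_t=\delta_{t+1}/\lambda\geq2/\lambda$, so
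$$z_t<2-(u_*+2)/\lambda<1.$$
This contradiction completes the proof.
\end{proof}

\section{Small slopes, and the end of the proof}\label{s:small}

The last case is the following.

\begin{proposition}\label{small}
If $1<\lambda<2$ and $d\geq3$, then hyperbolic maps are not dense in $I_d(\log\lambda)$.
\end{proposition}

\begin{proof}
Let $T(y)=1-\lambda|y|$ be the tent map. There are two cases.

\emph{Suppose that $0$ is not periodic for $T$.} By adding $d-2$ short laps near the right endpoint of $T$, we get an expander whose turning values are all less than $c_2$. By Lemma \ref{realize}, the maps in $I_d(\log\lambda)$ whose critical values are all less than $\gamma_2$ form a non-empty open subset. Suppose that such a map is hyperbolic. Let $\pi$, $g$ be as in Theorem \ref{MT}, and $x_j=\pi(\gamma_j)$.

The map $g$ sends $[\pi(0),x_{d-1}]$ into $I=[\pi(0),x_2]$. If $I$ were a point, then $g$ would be affine, which is impossible. So $g|_I$ is an affine copy of a restriction of $T$, with turning point $x_1$. By Lemma \ref{hyp}, the orbit of $x_1$ contains a periodic point $x_j$. This orbit is bounded above by $g(x_1)\leq x_2$, so $x_j$ equals $x_1$ or $g(x_1)$. As $x_1$ is the only preimage of $g(x_1)$ in $I$, it is periodic in both cases, a contradiction.

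\emph{Suppose that $0$ has period $N$.} Then $1\pm\lambda\pm\dots\pm\lambda^{N-1}=0$, so $\lambda$ is a unit. We shall construct a witness with three laps by folding $T$ near the point $1$. Fix $s_0>0$ so small that for $0\leq s\leq s_0$ we have $T^N(1-s)=1-\lambda^Ns$, with the intermediate iterates less than $1-s_0$. Let $Z$ be the set of $s\in(0,s_0]$ such that the orbit of $1-s$ contains $0$. It is a non-empty subset of $\Z[\lambda]$.

Let $v$ be the valuation at a prime above $2$, and choose $z\in Z$ with $v(z)$ minimal. For large $r$, define on $[1-\lambda,1]$
$$g(y)=T(\min\{y,2a-y\}),\qquad a=1-\delta,\quad\delta=\lambda^{-rN}z/2.$$
Then $g(1)=T(1-2\delta)$, and the $T$-orbit of $1-2\delta$ stays below $a$ until it reaches $0$. So $0$ is periodic for $g$. Its equation \eqref{relation} determines $a$, so $g$ is rigid.

Let $1-\xi_0,1-\xi_1,\dots$ be the successive visits of the orbit of $a$ to $[a,1]$, with $\xi_0=\delta$. If $a$ is captured, then $\xi_i\in\{0,\delta\}$ for some $i\geq1$. We have
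$$1-\xi_{i+1}=T^t(1-\xi'),\qquad\xi'=2\delta-\xi_i\in[\delta,2\delta],$$
for some $t\geq rN$. The lap of $T^t$ containing $1-\xi'$ is mapped onto an interval whose endpoints are in the $T$-orbit of $0$, so one of these endpoints is $1$. Therefore $\xi_{i+1}=\lambda^t|\xi'-\eta|$ for some $\eta\in[0,3\delta]$ with $T^t(1-\eta)=1$, and $\eta\in Z\cup\{0\}$. Both $v(\eta)$ and $v(2\delta)$ are at least $v(z)>v(\delta)$. By induction $v(\xi_i)=v(\delta)$, so $\xi_i\neq0$.

Now let $\sigma$ be an embedding with $\mu=|\sigma\lambda|<1$. The branches of $T^t$ have the form $\pm\lambda^ty+\sum_{j<t}\pm\lambda^j$, so
$$|\sigma\xi_{i+1}|\leq\mu^t\,(2|\sigma\delta|+|\sigma\xi_i|)+K,\qquad K=1+\frac1{1-\mu}.$$
For large $r$ we have $\mu^t\leq1/4$ and $|\sigma\delta|=\mu^{-rN}|\sigma z|/2>4K$. By induction $|\sigma\xi_i|<|\sigma\delta|$ for all $i\geq1$, so $\xi_i\neq\delta$. Thus $g$ is a witness, and Proposition \ref{obstruction} applies.
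\end{proof}

\begin{proof}[Proof of Theorems \ref{even} and \ref{odd}]
We may assume that $\lambda=e^h\in(1,d)$ is an algebraic integer, and by Proposition \ref{small} that $\lambda\geq2$. By Proposition \ref{obstruction}, it is enough to find a witness with at most $d$ laps.

If $\lambda$ is not nilpotent modulo $2$, it is given by Proposition \ref{nonnil}. If $\lambda$ is an even integer, it is given by Proposition \ref{integer}, unless $d=3$ and $\lambda=\lambda_1$. Let now $\lambda$ be irrational and nilpotent. If $\lambda<3$, we use Proposition \ref{three}, unless $\lambda=\lambda_n$ with $n\geq2$. In that case Proposition \ref{nil} (2) applies as soon as $d\geq4$. If $\lambda>3$, we use Proposition \ref{nil} (1), whose number of laps is at most $d$ unless $d$ is odd and $\lambda>d-1$.
\end{proof}

\subsection{A remark on odd degree}

The slopes $\lambda_n$ cannot be included in Proposition \ref{three}. For $\lambda=\lambda_n$ we have $\delta_j\geq2$ for $j\leq n$, and $\delta_{n+1}=0$. Since both turning orbits stay in $[-1,2]$, induction gives $y_j-z_j=\delta_j$ for $j\leq n+1$ and every $u$. So the two orbits always merge.

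For odd $d\geq5$ our limitation is of a different kind. When $\lambda$ is close to $d$, the orbits of the maxima spend a long time in the last lap, near the second fixed endpoint, while Lemma \ref{protect} only controls a cycle in the first lap. We do not know whether the conjecture holds for all the slopes left in Theorem \ref{odd} (1).

\section{Appendix}

We give here the two proofs postponed from section \ref{s:review}.

\begin{proof}[Proof of Lemma \ref{addlap}]
Suppose that $k$ is odd, so that $e_+$ is fixed. We continue $g$ beyond $e_+$ with slope $-\lambda$ until it takes the value $e_-$. The new turning point $e_+$ is fixed, and no old turning orbit meets it.

Suppose that $k$ is even, so that $g(e_+)=e_-$. Taking preimages in the first lap, we see that captured points accumulate at $e_-$, hence also at $e_+$. Choose a captured point $c$ larger than $c_{k-1}$ and than $\max g$. To the right of $c$, replace $g$ by a branch of slope $\lambda$ ending on the diagonal. The old turning orbits are unchanged, and so is the orbit of $c$.

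In both cases the old equations \eqref{relation} do not involve the new turning point, and the new equation determines it from the others. So the new map is rigid. The remaining conditions are clear.
\end{proof}

For the second lemma we use the fullness of the polynomial family (\cite{MS}, Theorems II.4.1 and II.6.4). Let $F$ be a continuous self-map of $[0,1]$ with $d$ laps, strictly monotone on each, with $F(0)=0$ and $F(1)\in\{0,1\}$. Assume that $F$ has no wandering intervals, that the immediate basin of each periodic attractor contains a turning point, and that each periodic turning point is attracting. Then $F$ is conjugate, by an increasing homeomorphism, to a map in $\Pol_d$.

\begin{proof}[Proof of Lemma \ref{realize}]
The captured points of $g$ form a countable, completely invariant set. Replace each of them, say $y$, by an interval $K_y$, with summable lengths. In affine coordinates $t\in[-1,1]$ on these intervals, map $K_y$ to $K_{g(y)}$ by $t\mapsto\pm t$ if $y$ is not a turning point, and by $t\mapsto\pm t^2$ if it is, with the signs dictated by continuity. This defines a map $F$ which is semiconjugate to $g$.

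The midpoints of the periodic intervals $K_y$ form attracting cycles which contain turning points, and they attract the interiors of all the $K_y$. Since $g$ is expanding, there are no other periodic attractors. For the same reason, the iterates of an interval which is not contained in some $K_y$ cover a turning point infinitely often. So $F$ has no wandering intervals, and it is conjugate to some $f\in\Pol_d$.

Ergodic measures of positive entropy give no mass to the $K_y$, and the semiconjugacy is injective elsewhere. Hence $h(f)=h(g)=\log\lambda$. The last claim of the lemma holds because $F$ maps midpoints to midpoints.
\end{proof}

\begin{thebibliography}{BCK}

\bibitem[BCK]{BCK} H. Bruin, C. Carminati, C. Kalle, \emph{Matching for generalised $\beta$-transformations}, Indag. Math. 28 (2017), 55--73.

\bibitem[BvS]{BvS} H. Bruin, S. van Strien, \emph{Monotonicity of entropy for real multimodal maps}, J. Amer. Math. Soc. 28 (2015), 1--61.

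\bibitem[Ko]{Ko} O. Kozlovski, \emph{On the structure of isentropes of real polynomials}, J. London Math. Soc. 100 (2019), 159--182; arXiv:1901.06906.

\bibitem[KSS]{KSS} O. Kozlovski, W. Shen, S. van Strien, \emph{Rigidity for real polynomials}, Ann. of Math. 165 (2007), 749--841.

\bibitem[MS]{MS} W. de Melo, S. van Strien, \emph{One-dimensional dynamics}, Springer, Berlin, 1993.

\bibitem[MT]{MT} J. Milnor, W. Thurston, \emph{On iterated maps of the interval}, Lecture Notes in Math. 1342, Springer, 1988, 465--563.

\bibitem[MTr]{MTr} J. Milnor, C. Tresser, \emph{On entropy and monotonicity for real cubic maps}, Comm. Math. Phys. 209 (2000), 123--178.

\bibitem[Sch]{Sch} K. Schmidt, \emph{On periodic expansions of Pisot numbers and Salem numbers}, Bull. London Math. Soc. 12 (1980), 269--278.

\bibitem[Th]{Th} W. Thurston, \emph{Entropy in dimension one}, in: Frontiers in complex dynamics, Princeton Univ. Press, 2014; arXiv:1402.2008.

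\bibitem[Ti]{Ti} G. Tiozzo, \emph{Galois conjugates of entropies of real unimodal maps}, arXiv:1310.7647.

\end{thebibliography}

\end{document}
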